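\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amssymb,dsfont}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\chf{{\mathds 1}}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\G}{\mathcal G}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\mrk}{\operatorname{mrk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title{Non-classifiable C$^*$-algebras of Cantor minimal systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the radius of comparison of the crossed product by a minimal action of an amenable group from below by half of the mean rank of the abelianized isotropy groups. We use this bound to construct minimal, topologically free, uniquely ergodic actions of elementary amenable groups on the Cantor set whose crossed products are simple but not $\ZZ$-stable. The radius of comparison can take any value in $(0,+\infty]$, and there are examples in which the group has two generators and the action is profinite.
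\end{abstract}


\maketitle

\section*{Introduction}

Crossed products by minimal actions are among the main examples in the classification theory of nuclear C$^*$-algebras. If a countable amenable group $\Gamma$ acts on an infinite compact metrizable space $X$, then $C(X)\rtimes\Gamma$ is nuclear and satisfies the UCT, and it is simple exactly when the action is minimal and topologically free~\cite{AS}. Whether such a simple algebra is classifiable therefore depends on one property, absorption of the Jiang-Su algebra $\ZZ$. Giol and Kerr~\cite{GK} showed that this property can fail when $X$ is infinite dimensional. For the Cantor set there is a long series of positive results. Kerr~\cite{K} proved $\ZZ$-stability for free minimal almost finite actions, Kerr and Naryshkin~\cite{KN} established almost finiteness of free actions of elementary amenable groups, and the recent preprint of Elek and Tim\'ar~\cite{ET} deals with arbitrary minimal amenable principal ample groupoids. Simplicity, however, does not require the transformation groupoid to be principal. Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin~\cite{G5} extended much of the theory to actions that are free almost everywhere with respect to every invariant measure. Joseph~\cite{J} found minimal topologically free actions of amenable groups without this property, but their crossed products turned out to be classifiable as well~\cite{G5}; see also~\cite{HW}. This leaves the question whether every simple crossed product of the Cantor set by an amenable group is classifiable.

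We show that the answer is negative. Our starting point is Neshveyev's description~\cite{N} of the tracial states on $C(X)\rtimes\Gamma$ in terms of invariant measures~$\mu$ and fields of traces on the isotropy groups $\Gamma_x$. It shows that the characters of $\Gamma_x$ play the role of additional points of the space. They form a compact group, which can have a positive number of dimensions per point of the orbit even when $X$ is zero dimensional. We call this number the mean rank of the isotropy and denote it by $\mrk(\mu)$. Our main general result, Theorem~\ref{tlower}, is that
$$
\rc(C(X)\rtimes\Gamma)\ge\tfrac12\mrk(\mu)
$$
for every minimal action, where $\rc$ is the radius of comparison. Since simple $\ZZ$-stable algebras have $\rc=0$, this is an obstruction to classifiability. In contrast to mean dimension, it is purely measure-theoretic.

We then show that positive mean rank is compatible with topological freeness. For every $r\in(0,+\infty]$ we construct a minimal, topologically free, uniquely ergodic action of a locally virtually abelian group on the Cantor set for which both sides of the above inequality are equal to $r$ (Theorem~\ref{tall}). Moreover, classifiability fails already for odometers. There is an elementary amenable group $\Gamma$ with two generators and a chain of finite index subgroups~$\Gamma_n$ with trivial intersection such that the simple C$^*$-algebra $C(\varprojlim\Gamma/\Gamma_n)\rtimes\Gamma$ is not $\ZZ$-stable (Theorem~\ref{tfg}).

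The lower bound is proved in Section~\ref{s1}. The use of Chern classes there goes back to Villadsen~\cite{V}, and the idea of testing comparison on long pieces of orbits to~\cite{GK} and~\cite{HP}; in our case the vector bundles live on the duals of the isotropy groups rather than on $X$. In Section~\ref{s2} we prove an upper bound when the isotropy groups are locally virtually abelian. For profinite actions with such isotropy the two bounds place $2\rc$ between the growth rate of the first Betti numbers of the groups $\Gamma_n$ and their rank gradient. The examples are constructed in Section~\ref{s3}.

\bigskip

\section{Comparison in crossed products with isotropy} \label{s1}

All C$^*$-algebras whose comparison properties we consider are unital and nuclear, so we can use traces instead of quasitraces. For positive matrices $a$ and $b$ over such an algebra $A$ we write $a\precsim b$ if $v_n^*bv_n\to a$ for some rectangular matrices $v_n$ over $A$. A bounded trace $\tau$ on $A$ defines a dimension function $d_\tau(a)=\lim_n(\Tr\otimes\tau)(a^{1/n})$, which is the trace of the support projection of $a$. Recall that $A$ has $r$-comparison if
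$$
d_\tau(a)+r<d_\tau(b)\ \ \hbox{for all tracial states}\ \ \tau
$$
implies $a\precsim b$. The radius of comparison $\rc(A)$, introduced by Toms~\cite{T1}, is the infimum of all such $r\ge0$. If $A$ is simple, separable, infinite dimensional, has a tracial state and $\rc(A)>0$, then $A$ is not $\ZZ$-stable~\cite{R}, and hence it has infinite nuclear dimension~\cite{W}.

\smallskip

Let $\Gamma$ be a countable amenable group acting minimally on an infinite compact metrizable space $X$. Then all orbits are infinite, and every invariant probability measure $\mu$ is nonatomic and has full support. By~\cite{CFW} the orbit equivalence relation is $\mu$-hyperfinite, that is, off a null set it is an increasing union of Borel equivalence relations with finite classes. We denote the canonical unitaries in $C(X)\rtimes\Gamma$ by $u_g$, $g\in\Gamma$.

For $x\in X$, let $\Gamma_x$ be the stabilizer of $x$ and put $V_x=\Gamma_x^{ab}\otimes\Q$. If $y=hx$ and $g\in\Gamma_y$, then the class of $h^{-1}gh$ in $V_x$ does not depend on the choice of $h$. We denote it by $[g,y]$. We say that a Borel subset $\Sigma$ of the isotropy bundle $\{(g,y)\in\Gamma\times X\mid gy=y\}$ is \emph{independent} if for every $x\in X$ the family
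$$
[g,y],\ \ \hbox{where}\ \ (g,y)\in\Sigma\ \ \hbox{and}\ \ y\in\Gamma x,
$$
is linearly independent in $V_x$. Given an invariant probability measure $\mu$, let $\hat\mu$ be the product of the counting measure on $\Gamma$ and $\mu$. Define the \emph{mean rank of the isotropy} by
$$
\mrk(\mu)=\sup\{\hat\mu(\Sigma)\mid\Sigma\ \hbox{is independent}\}.
$$
For example, if $\Z\wr\Z$ acts through a minimal action of its quotient $\Z$, and $g$ generates one of the copies of $\Z$ in the base group, then $\{g\}\times X$ is independent. The name is borrowed from the mean rank of modules over group rings~\cite{LL}.

\begin{theorem} \label{tlower}
For every minimal action of a countable amenable group $\Gamma$ on an infinite compact metrizable space $X$ and every invariant probability measure $\mu$ on $X$ we have
$$
\rc(C(X)\rtimes\Gamma)\ge\tfrac12\mrk(\mu).
$$
\end{theorem}

For the proof we need two lemmas. The first arranges independent elements in pairs.

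\begin{lemma} \label{lpairs}
Assume $\mu$ is ergodic and $0\le 2r<\mrk(\mu)$. Then there exist nonempty compact sets $Y_1,\dots,Y_n\subset X$ and elements $g_i,h_i\in\Gamma$ fixing $Y_i$ pointwise such that $\sum_i\mu(Y_i)>r$ and, for every $x\in X$, the family
$$
[g_i,y],\ [h_i,y],\ \ \hbox{where}\ \ 1\le i\le n\ \ \hbox{and}\ \ y\in Y_i\cap\Gamma x,
$$
is linearly independent in $V_x$.
\end{lemma}

\bp Since $\hat\mu$ is nonatomic, there are disjoint sets $\Sigma'$ and $\Sigma''$ with independent union such that $r<\hat\mu(\Sigma')=\hat\mu(\Sigma'')<\infty$. By ergodicity, any two subsets of $\Gamma\times X$ of positive measure contain subsets of the form $\{g\}\times Y$ and $\{g'\}\times kY$, respectively, with $k\in\Gamma$ and $\mu(Y)>0$. By exhaustion we get countable partitions, modulo null sets, of $\Sigma'$ into sets $\{g_i\}\times Y_i$ and of $\Sigma''$ into sets $\{g_i'\}\times k_iY_i$. Put $h_i=k_i^{-1}g_i'k_i$, so that $[h_i,y]=[g_i',k_iy]$ for $y\in Y_i$. It remains to keep finitely many of the sets $Y_i$ and replace them by compact subsets of almost the same measure.
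\ep

The second lemma provides a substitute for the Bott projection of two unitaries that need not commute. Fix a rank one projection $P\in M_2(C(\T^2))$ whose first Chern class generates $H^2(\T^2;\Z)$.

\begin{lemma} \label{lbott}
Let $H$ be a countable group with $H^{ab}=\Z^2$, and let $q\colon C^*(H)\to C(\T^2)$ be the quotient map. Then there exists a positive element $c\in M_3(C^*(H))$ such that $q(c)=P\oplus0$ and $d_\varphi(c)\ge\varphi(1)$ for every bounded trace $\varphi$ on $C^*(H)$.
\end{lemma}

\bp Put $c=c_1\oplus c_2$, where $c_1$ is a positive lift of $P$ and $c_2$ is a strictly positive element of $\ker q$. The support $z$ of $c_2$ is a central projection in $C^*(H)^{**}$, and the trace $\varphi((1-z)\,\cdot)$ factors through $q$. Since $\Tr P=1$, we get $d_\varphi(c_1)\ge\varphi(1-z)$, while $d_\varphi(c_2)=\varphi(z)$.
\ep

\bp[Proof of Theorem~\ref{tlower}] Put $A=C(X)\rtimes\Gamma$ and assume $0\le2r<\mrk(\mu)$. We will show that $A$ does not have $r$-comparison. If $\hat\mu(\Sigma)>2r$, then the same inequality holds for one of the ergodic components of $\mu$, so we may assume that $\mu$ is ergodic. Take $Y_i,g_i,h_i$ as in Lemma~\ref{lpairs}. Choose $\delta>0$ such that $r+\delta<\sum_i\mu(Y_i)$, and an integer $N\ge r+\delta$.

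As the orbits are infinite, there is a nonempty open set with more than $1/\delta$ pairwise disjoint translates. Let $a\in C(X)$, $0\le a\le1$, be supported on this set and equal to $1$ on a nonempty open set $W$. Then $d_\tau(a)<\delta$ for every tracial state $\tau$. Put $\eta=\mu(W)/3>0$.

\smallskip

We next construct $b$. Let $H_i$ be the group generated by $g_i$ and $h_i$, and let $F_i\supset Y_i$ be the set of its fixed points. By linear independence, $g_i$ and $h_i$ define a basis of $H_i^{ab}\cong\Z^2$. Let $c_i\in M_3(C^*(H_i))\subset M_3(A)$ be the element given by Lemma~\ref{lbott}. Choose $f_i\in C(X)$ such that $0\le f_i\le1$, $f_i=1$ on $Y_i$ and the open sets $U_i=\{f_i>0\}$ satisfy
$$
4\sum_i\mu(U_i\setminus Y_i)<\eta.
$$
Take $e_i\in C(X)_+$ with $\{e_i>0\}=U_i\setminus F_i$, and put $b_i=f_ic_if_i\oplus e_i\in M_4(A)$.

Let $\tau$ be a tracial state on $A$, and let $\nu$ be the invariant measure defined by $\tau|_{C(X)}$. In the von Neumann algebra $\pi_\tau(A)''$ every bounded Borel function supported on $F_i$ commutes with $C^*(H_i)$. Hence $\varphi=\tau(\chf_{U_i\cap F_i}\,\cdot)$ is a trace on $C^*(H_i)$. (In terms of the field of traces $\{\varphi_x\}_x$ associated with $\tau$ in \cite[Theorem~2.1]{N}, it is the integral of $\varphi_x|_{C^*(H_i)}$ over $U_i\cap F_i$.) For the same reason the projection $\chf_{F_i}$ commutes with $f_ic_if_i$, and the support of their product is $\chf_{U_i\cap F_i}$ times the support of $c_i$. Therefore
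\begin{equation} \label{ebi}
d_\tau(b_i)\ge d_\varphi(c_i)+\nu(U_i\setminus F_i)\ge\nu(U_i)\ge\int_Xf_i\,d\nu.
\end{equation}

The sum of these integrals exceeds $r+\delta$ when $\nu=\mu$. To deal with the other invariant measures we add one more summand. By the mean ergodic theorem there is a convex combination $f$ of translates of $\sum_if_i$ such that the open set $O=\{f<r+\delta\}$ satisfies $N\mu(O)<\eta$. Take $e\in C(X)_+$ with $\{e>0\}=O$, and put
$$
b=b_1\oplus\dots\oplus b_n\oplus e^{\oplus N}\in M_k(A),\ \ \hbox{where}\ \ k=4n+N.
$$
Since $f+N\chf_O\ge r+\delta$ everywhere, for every tracial state $\tau$ we get from \eqref{ebi} that
$$
d_\tau(b)\ge\int_X(f+N\chf_O)d\nu\ge r+\delta>d_\tau(a)+r.
$$

\smallskip

It remains to show that $a\not\precsim b$. Assume the contrary. Then $\|v^*bv-a\|<1$ for a column $v\in A^k$ with entries in $\sum_{g\in S}C(X)u_g$, where $S\subset\Gamma$ is finite. Consider the function
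$$
w=4\sum_i\chf_{U_i\setminus Y_i}+N\chf_O,\ \ \hbox{so that}\ \ \int_Xw\,d\mu<2\eta.
$$
By hyperfiniteness there is a Borel subrelation of the orbit equivalence relation, with finite classes, such that the set $D$ of points $y$ whose class contains $Sy$ has measure greater than $1-\eta$. Then $\int(\chf_{W\cap D}-w)d\mu>0$. Averaging over the classes does not change the integral, so there is a class $T$ such that
\begin{equation} \label{ecount}
m:=|T\cap W\cap D|>l:=\sum_{y\in T}w(y).
\end{equation}

Fix $x\in T$. Let $K$ be the group of characters of $\Gamma_x^{ab}$ that are trivial on the torsion subgroup. It is a projective limit of tori, so its rational \v{C}ech cohomology ring is the exterior algebra of $V_x$. For every $y\in\Gamma x$ choose $s_y\in\Gamma$ with $s_yx=y$. Every $\chi\in K$ induces a representation $\pi_\chi$ of $A$ on $\ell^2(\Gamma x)$, given by
$$
\pi_\chi(f')\delta_y=f'(y)\delta_y\ \ \hbox{for}\ \ f'\in C(X),\ \ \ \pi_\chi(u_g)\delta_y=\chi(s_{gy}^{-1}gs_y)\delta_{gy}.
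$$
The operator $\pi_\chi(v)$ maps $\ell^2(T\cap W\cap D)$ into $\ell^2(T)\otimes\C^k$, and this map depends continuously on~$\chi$.

If $y\in Y_i$, then $C^*(H_i)$ acts on $\delta_y$ by a character. Hence $\pi_\chi(b_i)$ acts on $\delta_y\otimes\C^4$ as the rank one projection
$$
P\big(\chi(s_y^{-1}g_is_y),\chi(s_y^{-1}h_is_y)\big)\oplus0\oplus0.
$$
As $\chi$ varies, the ranges of these projections form a line bundle $L_{i,y}$ over $K$ with rational first Chern class $\pm[g_i,y]\wedge[h_i,y]$. If $y\notin U_i$, then $\pi_\chi(b_i)$ vanishes on $\delta_y\otimes\C^4$, and if $y\notin O$, then $\pi_\chi(e)\delta_y=0$. Put
$$
E=\bigoplus_{i=1}^n\bigoplus_{y\in T\cap Y_i}L_{i,y}.
$$
The remaining coordinates of $\ell^2(T)\otimes\C^k$, those with $y\in U_i\setminus Y_i$ in the block of $b_i$ and those with $y\in O$ in the blocks of $e$, span a fixed subspace $\C^l$. Let $Q_\chi$ be the orthogonal projection of $\ell^2(T)\otimes\C^k$ onto $E_\chi\oplus\C^l$. We have just seen that $\pi_\chi(b)$ vanishes on the kernel of $Q_\chi$.

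For every unit vector $\xi\in\ell^2(T\cap W\cap D)$ we have $\pi_\chi(a)\xi=\xi$, hence $\pi_\chi(bv)\xi\ne0$ and therefore $Q_\chi\pi_\chi(v)\xi\ne0$. Thus the trivial bundle of rank $m$ embeds into $E\oplus\C^l$. Its complement has the same Chern classes as $E$, and by \eqref{ecount} it has smaller rank than $E$. So $E$ has positive rank and its top Chern class is zero. But rationally this class is
$$
\pm\bigwedge_{i}\bigwedge_{y\in T\cap Y_i}[g_i,y]\wedge[h_i,y],
$$
which is nonzero by Lemma~\ref{lpairs}. This contradiction proves the theorem.
\ep

\bigskip

\section{Upper bounds and profinite actions} \label{s2}

For a finitely generated group $H$, denote by $d(H)$ the minimal number of generators and by $b_1(H)$ the dimension of $H^{ab}\otimes\Q$. We will use the following result of Toms~\cite[Theorem~5.1]{T2}: if $B$ is a separable recursive subhomogeneous algebra, built by successive pullbacks from the algebras $M_{n_j}(C(Z_j))$, then $\rc(B)\le\max_j\dim Z_j/(2n_j)$. Note also that $\rc(M_n(B))=\rc(B)/n$ by definition.

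\begin{lemma} \label{lvab}
Let $H$ be a finitely generated group with a free abelian normal subgroup $\Lambda$ of finite index. Then
$$
\rc(C^*(H))\le\frac12\max_{H'}\frac{b_1(H')}{[H:H']}\le\frac{d(H)}2,
$$
where $H'$ runs through the subgroups of $H$ containing $\Lambda$.
\end{lemma}

\bp Put $G=H/\Lambda$. Then $C^*(H)$ is a twisted crossed product $C(\hat\Lambda)\rtimes_\omega G$. By~\cite{I} the torus $\hat\Lambda$ has the structure of a finite $G$-CW complex. Attaching a cell $G/G'\times D^j$, with $G'=H'/\Lambda$, corresponds to taking a pullback, over the boundary of the cell, with the algebra
$$
C(G/G'\times D^j)\rtimes_\omega G\cong M_{[H:H']}(C(D^j)\rtimes_\omega G').
$$
Here $G'$ acts trivially on the disc $D^j$. The group $C(D^j,\T)$ is the product of $\T$ and a real vector space, so the cocycle $\omega$ on the finite group $G'$ is cohomologous to a constant one. Hence the above algebra is a direct sum of algebras $M_n(C(D^j))$ with $n\ge[H:H']$. At the same time $j$ does not exceed the dimension of the set of $G'$-fixed points in $\hat\Lambda$, which is $b_1(H')$. The first inequality now follows from the theorem of Toms. The second holds because $d(H')\le[H:H']d(H)$.
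\ep

Assume an action on the Cantor set has a unique invariant probability measure $\mu$. We say that it has comparison if, whenever $U$ and $U'$ are clopen sets with $\mu(U)<\mu(U')$, the set $U$ can be partitioned into clopen subsets that have pairwise disjoint translates inside $U'$. In this case $\chf_U\precsim\chf_{U'}$ in the crossed product.

\begin{theorem} \label{tupper}
Assume an amenable group $\Gamma$ with $d$ generators acts on the Cantor set $X$, and the action is minimal, topologically free, uniquely ergodic and has comparison. If almost all stabilizers are locally virtually abelian, then
$$
\rc(C(X)\rtimes\Gamma)\le\frac{d-1}2.
$$
\end{theorem}

The general scheme of the proof is that of Niu~\cite{Niu} for free actions. Clopen Rokhlin towers are not available, however, since the fixed point sets are nowhere dense but can have positive measure. We will compare elements in a Borel crossed product and then return to continuous functions by Lusin's theorem.

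\bp Put $A=C(X)\rtimes\Gamma$, and let $\mu$ be the invariant measure. Fix $r'>r>(d-1)/2$ and positive contractions $a,b_0\in M_k(A)$ such that $d_\tau(a)+r'<d_\tau(b_0)$ for all tracial states $\tau$. We have to show that $a\precsim b_0$.

We first split off a small piece of $b_0$. Let $c$ be a nonzero diagonal entry of $b_0$. Its conditional expectation onto $C(X)$ takes a value $\lambda>0$ at some point with trivial stabilizer. For every sufficiently small clopen neighbourhood $U$ of this point we have $\|\chf_Uc\chf_U-\lambda\chf_U\|<\lambda$, so $\chf_U\precsim b_0$. Fix such a $U$ with $\mu(U)<r'-r$. The hereditary subalgebra generated by $b_0$ contains a projection $q$ equivalent to $\chf_U$. Then, with $b=(1-q)b_0(1-q)$, the element $b_0$ is Cuntz equivalent to $b\oplus\chf_U$. In particular, $d_\tau(a)+r<d_\tau(b)$ for all $\tau$. It suffices to prove that
\begin{equation} \label{egoal}
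(a-4\eps)_+\precsim b\oplus\chf_U\ \ \hbox{for all}\ \ 0<\eps<1.
\end{equation}

Fix $\eps$, and put $\phi(t)=\min\{t/\eps,1\}$ and $\psi(t)=\min\{(t-\kappa)_+/\kappa,1\}$. By compactness of the tracial state space we can choose $\kappa>0$ such that $\tau(\phi(a))+r<\tau(\psi(b))$ for all $\tau$, where we write $\tau$ for $\Tr\otimes\tau$. Choose positive contractions $a'$ and $b'$ that are finite sums $\sum_gu_gf_g$ with locally constant coefficients, such that $\|a-a'\|<\eps$, $\|b-b'\|<\eps\kappa$ and still
\begin{equation} \label{egap}
\tau(\phi(a'))+r<\tau(\psi(b'))\ \ \hbox{for all tracial states}\ \ \tau\ \ \hbox{on}\ \ A.
\end{equation}
Fix a generating set $S$ of $\Gamma$ with $d$ elements, and let $\ell$ be a bound for the word lengths of the group elements appearing in $a'$ and $b'$.

\smallskip

By a tile we mean a finite set $T\subset X$ that is connected by the edges $(s,y)$ with $s\in S$ and $y,sy\in T$. These edges generate a subgroupoid $\G_T$ of the transformation groupoid $\Gamma\times X$. It is transitive on $T$, and its isotropy group $H_T$ is a quotient of the fundamental group of the graph $T$. Hence $d(H_T)\le(d-1)|T|+1$. Let $T_R$ be the set of points $y\in T$ such that $gy\in T$ for all $g$ of length at most $R$; for such $g$ and $y$ we have $(g,y)\in\G_T$. We say that $T$ is $R$-good if $|T_R|>(1-1/R)|T|$. Note that then $|T|>R$, since the orbits are infinite.

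For an $R$-good tile $T$ with $R\ge\ell$, let $A_T\cong M_{|T_\ell|}(C^*(H_T))$ be the C$^*$-algebra of the reduction of $\G_T$ to $T_\ell$. Restriction of functions to this groupoid is implemented by a compression of a regular representation, so it defines a unital completely positive map $E_T\colon A\to A_T$. We claim that, if $R$ is large enough, then for every $R$-good tile
\begin{equation} \label{egap2}
\tau(\phi(E_T(a')))+r<\tau(\psi(E_T(b')))\ \ \hbox{for all tracial states}\ \ \tau\ \ \hbox{on}\ \ A_T.
\end{equation}
Indeed, if $c,c'\in A$ involve only group elements of length at most $j$, then
$$
(E_T(cc')-E_T(c)E_T(c'))\chf_{T_{\ell+2j}}=0,
$$
and for $R\ge\ell+2j$ every tracial state on $A_T$ is greater than $1-1/R$ on $\chf_{T_{\ell+2j}}$. Therefore a sequence of tiles and traces violating \eqref{egap2}, with $R\to\infty$, would define a unital $*$-homomorphism from $A$ into the tracial ultraproduct of the algebras $A_T$. The resulting tracial state on $A$ would violate~\eqref{egap}.

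If $H_T$ is virtually abelian, then by Lemma~\ref{lvab} we also have, for $R$ large enough,
$$
\rc(A_T)\le\frac{(d-1)|T|+1}{2|T_\ell|}<r.
$$
Then \eqref{egap2} gives $(E_T(a')-\eps)_+\precsim(E_T(b')-\kappa)_+$. Choose $w\in M_k(A_T)$ such that the distance from $w^*(E_T(b')-\kappa)_+w$ to $(E_T(a')-\eps)_+$ is less than $\eps$, and put $v_T=\gamma(E_T(b'))w$, where $\gamma(t)=((t-\kappa)_+/t)^{1/2}$. Since $\gamma(t)^2\le(t-\kappa)_+/\kappa$, we have
\begin{equation} \label{evT}
\|v_T\|^2<1/\kappa\ \ \hbox{and}\ \ \|v_T^*E_T(b')v_T-E_T(a')\|<2\eps.
\end{equation}
After a small perturbation we may assume that $v_T$ is a finitely supported function on $\G_T$. Fix a Borel linear order on $X$. By the type of $T$ we mean the isomorphism class of the ordered $S$-labelled graph $T$ together with the values of the coefficients of $a'$ and $b'$ on $T$. There are countably many types, and we can choose $v_T$ depending only on the type.

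\smallskip

By hyperfiniteness, off a null set, $X$ has a Borel partition into tiles $T$ such that the union of the sets $T\setminus T_R$ has measure less than $1/R^2$; to make the classes connected we split them into components. The tiles that are not $R$-good cover a set of measure less than $1/R$. Discard them, as well as the null set of tiles for which $H_T$ is not virtually abelian, and then all but finitely many types. We can do this so that the union $Z_0$ of the sets $T_\ell$ over the remaining tiles has measure greater than $1-3/R$.

Let $B(X)$ be the algebra of bounded Borel functions. The elements $v_T$ together define a finite sum $v=\sum_gu_gf_g\in M_k(B(X)\rtimes\Gamma)$ with $v=\chf_{Z_0}v\chf_{Z_0}$. By the choice of $\ell$, the element $\chf_{Z_0}a'\chf_{Z_0}$ is assembled in the same way from the elements $E_T(a')$, and similarly for $b'$. The norm on $B(X)\rtimes\Gamma$ is computed in the regular representations on the spaces $\ell^2(\Gamma\times\{x\})$, so the norm of an element assembled in this way is the supremum of the norms of its pieces. Hence \eqref{evT} gives
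$$
\|v^*bv-\chf_{Z_0}a\chf_{Z_0}\|<2\eps+\|v\|^2\|b-b'\|+\|a-a'\|<4\eps.
$$
By Lusin's theorem there is a compact set $Z\subset Z_0$, with $\mu(Z)>1-3/R$, on which the functions $f_g$ are continuous. Extending them continuously to $X$ we get $\tilde v\in M_k(A)$ with $\tilde v\chf_Z=v\chf_Z$. Then the self-adjoint element $c=\tilde v^*b\tilde v-a$ satisfies $\|\chf_Zc\chf_Z\|<4\eps$.

It follows that $\|pcp\|<4\eps$ for some projection $p\in C(X)$ with $p\ge\chf_Z$. Indeed, otherwise for every such $p$ there is a state $\varphi_p$ on $M_k(A)$ with $\varphi_p(p)=1$ and $|\varphi_p(c)|\ge4\eps$. Let $\varphi$ be a cluster point of these states as $p$ decreases to $\chf_Z$. By amenability its GNS-representation extends, via the spectral measure, to $M_k(B(X)\rtimes\Gamma)$. The cyclic vector is fixed by $\chf_Z$, so $4\eps\le|\varphi(c)|\le\|\chf_Zc\chf_Z\|$, a contradiction.

Thus $(pap-4\eps)_+\precsim b$. Write $a=a^{1/2}pa^{1/2}+a^{1/2}(1-p)a^{1/2}$ and recall that $(z^*z-t)_+$ is always Cuntz equivalent to $(zz^*-t)_+$. We get
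$$
(a-4\eps)_+\precsim(pap-4\eps)_+\oplus(1-p)^{\oplus k}\precsim b\oplus(1-p)^{\oplus k}.
$$
Finally, partition $U$ into $k$ nonempty clopen sets. If $R$ was taken so large that each of them has measure greater than $3/R$, then $(1-p)^{\oplus k}\precsim\chf_U$ by comparison. This proves~\eqref{egoal}.
\ep

Now let $\Gamma_1\supset\Gamma_2\supset\dots$ be finite index subgroups, not necessarily normal, of an infinite group $\Gamma$, with $\cap_n\Gamma_n=\{e\}$. Put $X_n=\Gamma/\Gamma_n$ and $X=\varprojlim X_n$, and denote by $x|_n$ the image of $x\in X$ in $X_n$. The action of $\Gamma$ on the Cantor set $X$ is minimal, uniquely ergodic and has comparison, since the actions on $X_n$ are transitive. It is topologically free, since the base point has trivial stabilizer.

\begin{corollary} \label{cprof}
Assume in addition that $\Gamma$ is finitely generated and amenable. Then
$$
\rc(C(X)\rtimes\Gamma)\ge\frac12\limsup_n\frac{b_1(\Gamma_n)}{[\Gamma:\Gamma_n]}.
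$$
If almost all stabilizers are locally virtually abelian, then also
$$
\rc(C(X)\rtimes\Gamma)\le\frac12\inf_n\frac{d(\Gamma_n)-1}{[\Gamma:\Gamma_n]}.
$$
\end{corollary}

\bp We have $C(X)\rtimes\Gamma\cong M_{[\Gamma:\Gamma_n]}(C(X')\rtimes\Gamma_n)$, where $X'=\varprojlim_m\Gamma_n/\Gamma_m$. So the second inequality follows from Theorem~\ref{tupper} applied to $\Gamma_n$.

For the first one we estimate $\mrk(\mu)$. Fix a finite generating set and $\eta>0$. The Schreier graphs~$X_n$ converge locally to the graph of the action on $(X,\mu)$, which is hyperfinite. By a theorem of Schramm~\cite{S} there is then a number $L$ such that every $X_n$ can be cut into components with at most $L$ vertices by removing at most $\eta|X_n|$ edges. Let $\Omega\subset\Gamma$ be the ball of radius $L$. The space $\Gamma_n^{ab}\otimes\Q$ is a quotient of the first rational homology of the graph $X_n$. Hence the classes $[g,y]$, with $g\in\Omega$ and $y=gy\in X_n$, span a subspace of codimension at most $\eta|X_n|$ in it.

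Order $\Omega$ and the sets $X_n$ linearly, so that the maps $X_{n+1}\to X_n$ are nondecreasing. This defines a linear order on $X$, and lexicographic orders on $\Omega\times X$ and $\Omega\times X_n$. Let $\Sigma$ be the set of pairs $(g,y)\in\Omega\times X$ such that $gy=y$ and $[g,y]$ is not a linear combination of the classes of smaller pairs over the same orbit. This set is Borel and independent. Define $\Sigma_n\subset\Omega\times X_n$ in the same way. It gives a basis of the above subspace, so $|\Sigma_n|\ge b_1(\Gamma_n)-\eta|X_n|$.

If $(g,y)\notin\Sigma$, then $(g,y|_n)\notin\Sigma_n$ for all large $n$. Indeed, either $g$ moves $y$, and then it moves $y|_n$ for large $n$, or $[g,y]$ is a combination of the classes of finitely many smaller pairs. Such a relation passes to $X_n$, and for large $n$ these pairs remain strictly smaller. By Fatou's lemma we get $\hat\mu(\Sigma)\ge\limsup_n|\Sigma_n|/|X_n|$. Since $\eta$ was arbitrary, it remains to apply Theorem~\ref{tlower}.
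\ep

\bigskip

\section{Non-classifiable crossed products of the Cantor set} \label{s3}

We now have to reconcile positive mean rank with topological freeness. In both of our constructions $X$ is a product of finite sets. A small part of every factor is a finite quotient of the group constructed so far, and it is responsible for topological freeness. The rest carries the independent elements of the isotropy. These parts play the roles of the point evaluations and the coordinate projections in Villadsen's construction~\cite{V}.

Independence will be checked using cocycles. If $\omega$ is a map from a transformation groupoid to an abelian group such that $\omega(gh,x)=\omega(g,hx)+\omega(h,x)$, then $\omega(\cdot,x)$ is a homomorphism on the stabilizer of $x$, and
\begin{equation} \label{ecoc}
\omega(h^{-1}gh,x)=\omega(g,hx)\ \ \hbox{whenever}\ \ ghx=hx.
\end{equation}

\begin{theorem} \label{tall}
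For every $r\in(0,+\infty]$ there exist a countable locally virtually abelian group $\Gamma$ and a minimal topologically free action of $\Gamma$ on the Cantor set $X$, with a unique invariant probability measure $\mu$ and with comparison, such that
$$
\rc(C(X)\rtimes\Gamma)=\tfrac12\mrk(\mu)=r.
$$
In particular, the simple nuclear C$^*$-algebra $C(X)\rtimes\Gamma$ is not $\ZZ$-stable.
\end{theorem}

\bp We will define finite sets $X_n=B_1\times\dots\times B_n$, with $|B_j|\ge2$, and integers $m_n\ge1$. Put
$$
\Lambda_n=\Big\{f\colon X_n\to\Z^{m_n}\ \Big|\ \sum_yf(y)=0\Big\}\ \ \hbox{and}\ \ G_n=\Lambda_n\rtimes\Sym(X_n).
$$
The group $G_n$ acts on $X_n$ through $\Sym(X_n)$.

Assume $G_1\subset\dots\subset G_n$ have been constructed and their nontrivial elements enumerated. Choose a finite quotient $Q_n$ of $G_n$ in which the first $n$ nontrivial elements of each of $G_1,\dots,G_n$ survive. Put $B_{n+1}=C_{n+1}\sqcup C'_{n+1}\sqcup Q_n$, where the finite sets $C_{n+1}\ne\emptyset$ and $C'_{n+1}$ will be specified below. Let $G_n$ act by translations on $Q_n$, trivially on the rest of $B_{n+1}$, and diagonally on $X_{n+1}=X_n\times B_{n+1}$. Take $m_{n+1}\ge m_n|C_{n+1}|$ and view $\Z^{m_n}\otimes\Z^{C_{n+1}}$ as a subgroup of $\Z^{m_{n+1}}$. For $g=(f,\sigma)\in G_n$, let $\sigma'$ be the permutation of $X_{n+1}$ defined by $g$, and put
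$$
f'(y,c)=\begin{cases}f(y)\otimes e_c,&\hbox{if}\ \ c\in C_{n+1},\\0,&\hbox{otherwise.}\end{cases}
$$
Since $\sigma'$ acts as $\sigma$ on $X_n\times\{c\}$ for every $c\in C_{n+1}$, the map $g\mapsto(f',\sigma')$ is an injective homomorphism $G_n\to G_{n+1}$.

The union $\Gamma=\cup_nG_n$ acts on $X=\prod_nB_n$. As $G_n$ acts transitively on $X_n$, this action is minimal, has comparison, and its only invariant probability measure $\mu$ is the product of the uniform measures. Every $g\ne e$ survives in $Q_n$ for all large $n$, and then it moves every point $x$ with $x_{n+1}\in Q_n$. Hence the points with $x_{n+1}\in Q_n$ for all $n$ have trivial stabilizers, and the action is topologically free.

\smallskip

Put $\rho_n=m_n/|X_n|$. We claim that
\begin{equation} \label{emrk}
\mrk(\mu)\ge\rho_n\prod_{l>n}\frac{|C_l|}{|B_l|}\ \ \hbox{for all}\ \ n.
\end{equation}
Fix different points $p,p'\in X_n$, and let $g_j\in\Lambda_n$, $1\le j\le m_n$, be the function equal to $e_j$ at $p$, to $-e_j$ at~$p'$ and to zero elsewhere. These elements fix pointwise the set $Y=\{p\}\times\prod_{l>n}C_l$. The right hand side of \eqref{emrk} is the measure of $\Sigma=\{g_1,\dots,g_{m_n}\}\times Y$, so we only need to check that $\Sigma$ is independent. A linear relation in $V_x$ between finitely many classes $[g_j,y]$ holds already in $(\Gamma_x\cap G_l)^{ab}\otimes\Q$ for large $l$. We may assume that the points $y$ involved lie in $G_lx$ and have different images in $X_l$. Consider the cocycle $\omega((f,\sigma),y)=f(\sigma(y|_l))$ on $G_l\times X$. By \eqref{ecoc} it maps $[g_j,y]$ to
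$$
e_j\otimes e_{y_{n+1}}\otimes\dots\otimes e_{y_l}.
$$
These vectors are linearly independent, so the relation is trivial. This proves \eqref{emrk}.

\smallskip

On the other hand, $C(X)\rtimes\Gamma$ is the inductive limit of the algebras $C(X_n)\rtimes G_n\cong M_{|X_n|}(C^*(H_n))$, where $H_n\supset\Lambda_n$ is the stabilizer of $p$ in $G_n$. If $\Lambda_n\subset H'\subset H_n$, then $b_1(H')$ is the dimension of the space of $H'$-invariant vectors in $\Lambda_n\otimes\Q$, that is, $m_n$ times the number of $H'$-orbits in $X_n\setminus\{p\}$. Since $H_n$ is transitive on this set, there are at most $[H_n:H']$ such orbits. By Lemma~\ref{lvab} we get $\rc(C(X_n)\rtimes G_n)\le\rho_n/2$. For unital algebras all of whose quotients are stably finite, the radius of comparison of an inductive limit is at most the lower limit of the radii of comparison, see \cite[Propositions~3.2.3 and~3.2.4]{BRTTW}. Hence
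\begin{equation} \label{erc}
\rc(C(X)\rtimes\Gamma)\le\tfrac12\liminf_n\rho_n.
\end{equation}

\smallskip

It remains to choose the parameters. If $r<\infty$, start with $\rho_1>2r$ and always take $m_{n+1}=m_n|C_{n+1}|$, so that $\rho_{n+1}=\rho_n|C_{n+1}|/|B_{n+1}|$. Whatever $Q_n$ is, the possible values of $|C_{n+1}|/|B_{n+1}|$ are dense in $[0,1]$, so we can arrange that $2r<\rho_{n+1}<2r+1/n$. Then the right hand side of \eqref{emrk} is $\lim_l\rho_l=2r$, and the result follows from \eqref{erc} and Theorem~\ref{tlower}. If $r=+\infty$, take $|C_{n+1}|/|B_{n+1}|\ge1-2^{-n}$ and $m_{n+1}\ge n|X_{n+1}|$. Then $\mrk(\mu)=+\infty$ by \eqref{emrk}, and Theorem~\ref{tlower} applies again.
\ep

These groups are not finitely generated. In view of Corollary~\ref{cprof}, to get a finitely generated example it is enough to find an amenable group and a chain of subgroups with trivial intersection whose first Betti numbers grow linearly in the index. This is impossible for chains of normal subgroups, for which even the rank gradient vanishes~\cite{AJN}. It turns out to be possible for general chains. We will encode infinitely many permutations in one generator by placing them far apart along the orbits of another, as in the embedding theorem of B.~H.~Neumann and H.~Neumann~\cite{NN}.

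\begin{theorem} \label{tfg}
For every $0<\eps<1$ there exist a group $\Gamma$ with two generators, which is an extension of $\Z$ by a locally virtually abelian normal subgroup, and finite index subgroups $\Gamma_1\supset\Gamma_2\supset\dots$ with trivial intersection such that $b_1(\Gamma_n)\ge(1-\eps)[\Gamma:\Gamma_n]$ for all $n$. For $X=\varprojlim\Gamma/\Gamma_n$ the C$^*$-algebra $C(X)\rtimes\Gamma$ is simple and nuclear, and
$$
\frac{1-\eps}2\le\rc(C(X)\rtimes\Gamma)\le\frac12.
$$
In particular, it is not $\ZZ$-stable.
\end{theorem}

\bp Let $F$ be the free group with generators $a$ and $t$. The normal closure $\Phi$ of $a$ is freely generated by the elements $a_i=t^{-i}at^i$, $i\in\Z$, and $F/\Phi\cong\Z$. We will construct finite $F$-sets $Z_n$ and normal subgroups $F=R_0\supset R_1\supset\dots$ such that the groups $F/R_n$ are virtually abelian.

Assume $R_{n-1}$ has been defined. As $F/R_{n-1}$ is residually finite, there is a homomorphism $\theta_n$ from $F$ onto a finite group $Q_n$ that is trivial on $R_{n-1}$ and nontrivial on every word of length at most $n$ lying outside $R_{n-1}$. Put $B_n=Q_n\sqcup C_n$ and $Z_n=\Z/k_n\Z\times B_n$. We choose the finite set $C_n$ and the integer $k_n\ge8n$ so that $k_1,|B_1|,\dots,k_n,|B_n|$ are different primes and
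\begin{equation} \label{eprod}
\prod_{j=1}^n\Big(1-\frac2{k_j}\Big)\frac{|C_j|}{|B_j|}>1-\eps.
\end{equation}
Define a map $\gamma_n\colon\Z/k_n\Z\to\Sym(B_n)$ as follows. For $|i|\le n$ let $\gamma_n(i)$ be the left translation by $\theta_n(a_i)$ on $Q_n$ and the identity on $C_n$. Let $\gamma_n(3n)$ and $\gamma_n(5n)$ be two involutions generating a transitive dihedral group of permutations of $B_n$. At all other points let $\gamma_n$ be the identity. Let $F$ act on $Z_n$ by
$$
t(z,w)=(z+1,w),\ \ a(z,w)=(z,\gamma_n(z)w),\ \ \hbox{so that}\ \ a_i(z,w)=(z,\gamma_n(z+i)w).
$$
This action is transitive. As the numbers $|Z_j|$ are pairwise coprime, the diagonal action on $X_n=Z_1\times\dots\times Z_n$ is transitive as well.

The element $a$ fixes every point of the set
$$
Y_n=\prod_{j=1}^n\{(z,w)\in Z_j\mid z\ne3j,5j\ \ \hbox{and}\ \ w\in C_j\}\subset X_n,
$$
and $|Y_n|>(1-\eps)|X_n|$ by \eqref{eprod}. Since $F$ is free, there is a unique cocycle $\omega_n\colon F\times X_n\to\Z^{Y_n}$ such that $\omega_n(t,y)=0$ for all $y$, $\omega_n(a,y)=e_y$ for $y\in Y_n$, and $\omega_n(a,y)=0$ for $y\notin Y_n$. Put
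$$
R_n=\{g\in R_{n-1}\mid gy=y\ \ \hbox{and}\ \ \omega_n(g,y)=0\ \ \hbox{for all}\ \ y\in X_n\}.
$$
This is the intersection of $R_{n-1}$ with the kernel of a homomorphism from $F$ into the virtually abelian group $(\Z^{Y_n})^{X_n}\rtimes\Sym(X_n)$. The inductive step is complete.

\smallskip

Put $R=\cap_nR_n$ and $\Gamma=F/R$. The actions on $X_n$ and the cocycles $\omega_n$ descend to $\Gamma$. Consider the point $x\in X=\prod_nZ_n$ whose $n$th coordinate is $(0,e)\in\Z/k_n\Z\times Q_n$, and let $\Gamma_n$ be the stabilizer of $x|_n$. Then $X=\varprojlim\Gamma/\Gamma_n$. By \eqref{ecoc} the homomorphism $\omega_n(\cdot,x|_n)\colon\Gamma_n\to\Z^{Y_n}$ is surjective, whence $b_1(\Gamma_n)\ge(1-\eps)[\Gamma:\Gamma_n]$.

Let us check that $\cap_n\Gamma_n$ is trivial. An element of $F\setminus\Phi$ acts by a nontrivial translation on $\Z/k_n\Z$ for large $n$, so it has no fixed points in $X$. In particular, $R\subset\Phi$ and all stabilizers lie in $\Phi/R$. If $g\in\Phi\setminus R$, then for large $n$ it is a word in the elements $a_i$ with $|i|\le n$, and $\theta_n(g)\ne e$. It then acts on $\{0\}\times Q_n$ as the translation by $\theta_n(g)$, so it moves $x$.

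\smallskip

We show next that $\Phi/R$ is locally virtually abelian. Let $I\subset\Z$ be an interval with $m$ elements, and let $\Phi_I$ be the group generated by $a_i$, $i\in I$. Put $N=2^m|X_m|$, and let $\Psi$ be the intersection of the kernels of all homomorphisms $\Phi_I\to\Sym(N)$. This subgroup has finite index in $\Phi_I$, acts trivially on every $\Phi_I$-orbit with at most $N$ points, and is mapped into itself by every endomorphism of $\Phi_I$. It suffices to prove that $[\Psi,\Psi]\subset R_n$ for all $n$. Assume that $[\Psi,\Psi]\subset R_{n-1}$, and take $g\in[\Psi,\Psi]$.

Note first that if $j>m$, then a translate $z+I$ meets at most one of the subsets $[-j,j]$, $\{3j\}$ and $\{5j\}$ of $\Z/k_j\Z$. Hence there are two possibilities for the action of $\Phi_I$ on the fibre $\{z\}\times B_j$. Either it factors through a group of order at most two, or it is trivial on $C_j$ and $h\in\Phi_I$ acts on $Q_j$ as the translation by
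$$
\theta_j(t^{-z}\pi(h)t^z).
$$
Here $z$ is represented by an integer such that $z+I$ meets $[-j,j]$ in $\Z$, and $\pi$ is the endomorphism of $\Phi_I$ that fixes $a_i$ if $|z+i|\le j$ and kills the other generators.

It follows that $g$ acts trivially on $Z_n$. For $n\le m$ this holds because $|Z_n|\le N$. For $n>m$ it is clear in the first of the above cases, while in the second we have $\pi(g)\in[\Psi,\Psi]\subset R_{n-1}$, and $\theta_n$ is trivial on the normal subgroup $R_{n-1}$. Thus $g$ acts trivially on $X_n$.

Now let $O$ be a $\Phi_I$-orbit in $X_n$. We have $\omega_n(a_i,y)=\omega_n(a,t^iy)$, and this is zero unless the $B_j$-coordinate of $y$ lies in $C_j$ for all $j\le n$. If $O$ contains no such point $y$, then $\omega_n$ vanishes on $\Phi_I\times O$. Assume that it contains one. Then for every $j>m$ the orbit of the $j$th coordinate of $y$ has at most two points. The group $\Phi_I$ acts on the product of these orbits through an elementary abelian $2$-group with $m$ generators, so $|O|\le2^m|X_m|=N$. Therefore $\Psi$ fixes every point $y'\in O$, and $\omega_n(\cdot,y')$ is a homomorphism from $\Psi$ to an abelian group. In both cases $\omega_n(g,\cdot)$ vanishes on $O$. Hence $g\in R_n$.

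\smallskip

Thus $\Gamma$ is an extension of $\Z$ by the locally virtually abelian group $\Phi/R$, and in particular it is amenable. As the stabilizers lie in $\Phi/R$, both inequalities of Corollary~\ref{cprof} apply. Since $d(\Gamma_n)-1\le[\Gamma:\Gamma_n]$ by Schreier's formula, they give the required bounds.
\ep

We close with two remarks. The number $\mrk(\mu)$ depends only on the measure preserving action, since an independent set can be restricted to any invariant conull Borel set. By Theorem~\ref{tlower}, every minimal topological model of the actions constructed above therefore has a crossed product with positive radius of comparison. So the failure of classifiability cannot be repaired by changing the space.

We do not obtain a complete criterion for $\ZZ$-stability, as we have no converse to Theorem~\ref{tlower} for general isotropy groups. In particular, we do not know whether a solvable group, or a finitely presented amenable group, can have a minimal topologically free action on the Cantor set with a non-classifiable crossed product.

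\end{document}
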